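\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\un}{\underline}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NUH}{{\rm NUH}}
\newcommand{\Sing}{\mathscr S}
\newcommand{\defn}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title[Symbolic dynamics for all hyperbolic measures]{Symbolic dynamics for all hyperbolic measures of maps with singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C^{1+\beta}$ map in any dimension, possibly non-invertible and with singularities, we construct one locally compact countable Markov shift that codes all adapted hyperbolic measures, continuously and finite-to-one. No lower bound on the Lyapunov exponents is fixed, and critical points need not be counted as singularities. The coding has any prescribed subexponential modulus of continuity. This answers a question of Buzzi, and is new already for surface diffeomorphisms.
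\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of Sarig \cite{Sar13} represents a $C^{1+\beta}$ surface diffeomorphism as a finite-to-one factor of a countable Markov shift, on a set that carries the invariant measures whose Lyapunov exponents avoid a given interval $[-\chi,\chi]$. There are now versions of this theorem for:
\begin{enumerate}[$\circ$]
\item diffeomorphisms in any dimension, by Ben Ovadia \cite{BO18};
\item surface maps with discontinuities, by Lima and Matheus \cite{LM};
\item non-invertible maps with singularities in any dimension, by Araujo, Lima and Poletti \cite{ALP};
\item flows with fixed points, by Li and Liu \cite{LL} and by Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY}.
\end{enumerate}
Each of them begins by fixing $\chi>0$, and the coding depends on this choice. Buzzi asked whether a surface diffeomorphism has a continuous finite-to-one coding of a set carrying \emph{all} hyperbolic measures, and whether the coding can be made injective \cite[Question 3]{Buz}. Ben Ovadia obtained a coding with $\chi=0$ for the orbits that satisfy a strong temperability condition, and left open whether these orbits carry every hyperbolic measure \cite{BO22}.

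In this paper we extend the main theorem of \cite{ALP} to $\chi=0$. We also remove its assumptions on inverse branches, so that the derivative may degenerate in an arbitrary way. We begin with two consequences for smooth maps. Below, $\wh f:\wh M\to\wh M$ is the natural extension of $f$, $\wh\mu$ is the lift of $\mu$, and $\Sigma^\#$ is the recurrent set of a topological Markov shift (TMS), see Section \ref{s-prelim}. A measure is \emph{hyperbolic} if almost everywhere it has no zero exponent. The exponent $-\infty$ is allowed.

\begin{theorem}\label{t-smooth}
Let $f$ be any $C^{1+\beta}$ map of a closed manifold $M$. There are a locally compact TMS $(\Sigma,\sigma)$ and a continuous map $\pi:\Sigma\to\wh M$, finite-to-one on $\Sigma^\#$, s.t. $\pi\circ\sigma=\wh f\circ\pi$ and:
\begin{enumerate}[{\rm(1)}]
\item An invariant probability measure $\mu$ is hyperbolic iff $\wh\mu$ is the image of a $\sigma$--invariant probability measure.
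\item Every H\"older continuous function on $M$ lifts to a function with summable variations.
\end{enumerate}
If local compactness is not required, $\pi$ can be taken injective.
\end{theorem}

For a diffeomorphism $\wh M$ is identified with $M$, so both parts of Buzzi's question have a positive answer, in every dimension. The second consequence was proved in \cite{ALP} for measures that are adapted to the critical set, under polynomial bounds near this set.

\begin{theorem}\label{t-equil}
For any $C^{1+\beta}$ map of a closed manifold, each H\"older continuous potential has at most countably many ergodic hyperbolic equilibrium measures.
\end{theorem}

\subsection{Statement of main theorem}

Let $M$ be a smooth Riemannian manifold of dimension $m$. It may be disconnected, non-compact, or have boundary. We truncate its distance $d$ at $1$. Fix a closed set $\Sing\subset M$, the \emph{singular set}, and a $C^1$ map $f:M\setminus\Sing\to M$. Put $\rho(x)=d(x,\Sing)$, with $\rho\equiv1$ if $\Sing=\emptyset$. For $z\notin\Sing$, identify $T_zM$ isometrically with $\R^m$ and let $\Psi_z$ be the exponential map at $z$. Let $B[s]\subset\R^m$ be the open ball with center $0$ and radius $s$.

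\defn{Regularity of $M$ and $f$} There are $a\geq1$, $c\in(0,1)$ and $\beta\in(0,1]$ s.t. the following holds for $r(z):=c\rho(z)^a$.
\begin{enumerate}[(H1)]
\item For every $s>0$, the set $\{\rho\geq s\}$ is totally bounded.
\item For $z\notin\Sing$, $\Psi_z$ is a diffeomorphism from $B[r(z)]$ onto $B(z,r(z))$, with $d(z,\Psi_z(\xi))=\|\xi\|$ and $\|(d\Psi_z)_\xi u\|=e^{\pm\|\xi\|/r(z)}\|u\|$.
\item Let $z,z'\notin\Sing$ and $r=\min\{r(z),r(z')\}$. If $f(B(z,r^2))$ meets $B(z',r^2)$, then $F=\Psi_{z'}^{-1}\circ f\circ\Psi_z$ is defined on $B[r^2]$, where $\|dF_\xi\|\leq r^{-1}$ and $\|dF_\xi-dF_\zeta\|\leq r^{-1}\|\xi-\zeta\|^\beta$.
\end{enumerate}

\begin{remark}\label{r-hyp}
No lower bound on $df$ is assumed. In particular, every $C^{1+\beta}$ map of a closed manifold satisfies (H1)--(H3) with $\Sing=\emptyset$.

The setting of \cite{ALP} is also included. There, $\Sing$ contains the discontinuities and the critical points, and the assumptions are called (A1)--(A7). Take $a$ equal to four times their exponent and $c$ small. Then (H2) follows from (A1) and (A3). Condition (H3) is the chain rule estimate in the proof of \cite[Theorem 3.3]{ALP}, which uses (A2), (A3) and the upper bounds on $df$ in (A5)--(A7). Condition (H1) is the precompactness used in the proof of \cite[Theorem 5.1]{ALP}, and we regard it as part of that setting.
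\end{remark}

\defn{Adapted measure} An $f$--invariant probability measure $\mu$ is \emph{adapted} if $\log\rho\in L^1(\mu)$. The condition is void when $\Sing=\emptyset$.

\defn{$\chi$--hyperbolic measure} Given $\chi\geq0$, $\mu$ is \emph{$\chi$--hyperbolic} if for $\mu$--a.e. $x$ and all nonzero $u\in T_xM$ we have $\limsup_{n\to\infty}\frac1n\log\|df^n_xu\|\notin[-\chi,\chi]$. Thus $0$--hyperbolic means hyperbolic.

\begin{theorem}[Main theorem]\label{t-main}
Assume {\rm(H1)--(H3)}. Let $\chi\geq0$, and let $\Omega(n)\geq0$ be any sequence with $\Omega(n)/n\to0$. There are a Borel set $\NUH^\#\subset\wh M$, a locally compact TMS $(\Sigma,\sigma)$, a map $\pi:\Sigma\to\wh M$ and $C>0$ s.t.:
\begin{enumerate}[{\rm(1)}]
\item $\pi\circ\sigma=\wh f\circ\pi$.
\item $\wh\mu[\NUH^\#]=1$ for every adapted $\chi$--hyperbolic measure $\mu$.
\item $\pi$ maps $\Sigma^\#$ onto $\NUH^\#$. This restriction is finite-to-one and has the Bowen property.
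\item If $R_k=R'_k$ for $|k|\leq n$, then $\wh d(\pi(\un R),\pi(\un R'))\leq Ce^{-\kappa n-\Omega(n)}$, where $\kappa=\frac14\min\{\chi,1\}$.
\item Every $\sigma$--invariant probability measure projects to a $\chi$--hyperbolic measure.
\end{enumerate}
\end{theorem}

For $\chi>0$ the map $\pi$ is H\"older continuous, and we recover the main theorem of \cite{ALP} under weaker assumptions, with a different definition of $\NUH^\#$. For $\chi=0$ one shift codes all adapted hyperbolic measures.

In the latter case the modulus in (4) cannot be made exponential. Indeed, Buzzi proved that a surface diffeomorphism has no H\"older continuous coding of all its ergodic measures of positive entropy unless their exponents are bounded away from zero \cite[Section 1]{Buz}. They are not bounded away from zero, for instance, for Katok's map \cite{Kat}.

\subsection{Method of proof}

We follow the outline of \cite{Sar13}, but use no graph transforms and construct no invariant manifolds. The steps are:
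\begin{enumerate}[(1)]
\item Measure hyperbolicity by the weighted $\ell^1$ norm $K$ of the Green function of $df$ along an orbit. This makes sense when $df$ is not invertible.
\item Define a scale $q=e^{-t}$ that varies along orbits at a rate $\ve$ proportional to $1/K$, by means of two greedy recursions with a \emph{drift}.
\item Partition the good orbits into cells whose size is a high power of $q$, and shadow the paths of cells.
\item Show that a recurrent path determines $K$ along its shadowed orbit up to a relative error $q^6$, and deduce that it determines $t$ up to a bounded error.
\item Refine the resulting locally finite cover.
\end{enumerate}

When $\chi=0$, the contraction available in one step is only of order $1/K$, so the scale must vary more slowly than this. Since $1/K$ has positive integral, the Birkhoff theorem provides such a scale almost everywhere, for every adapted hyperbolic measure. The difficulty is that a symbol knows $\ve$ only approximately. The errors add up during long excursions, which threatens local finiteness. The drift solves this problem: it makes the recursions contract faster than the errors of step (4) accumulate. A drift that decays slowly also yields the prescribed modulus of continuity.

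\subsection{Related literature}

\defn{Codings without a fixed $\chi$} Boyle and Buzzi merged the codings for $\chi\to0$ by a Borel construction that gives up continuity \cite{BB}. The closest work to ours is \cite{BO22}, extended to non-invertible maps by Xun, Zhang and Zhu \cite{XZZ}. The Lyapunov norm with $\chi=0$ and its non-uniform contraction rate appear in \cite{BO22}. There, the rate at which a chart may grow is a function of the size of the chart, and this is the source of the temperability condition. We do not decide whether that condition always holds. Unlike \cite{BO22}, we do not study the regularity of the invariant splitting on $\Sigma$.

\defn{Critical points} Stable manifolds for maps with degenerate derivative go back to Ruelle and Shub \cite{RS}. The codings in \cite{ALP,LOP,XZZ} treat critical points as singularities.

\defn{Tools} Coarse graining, greedy recursions for the scale, and the inverse problem are ideas of Sarig \cite{Sar13}. The identification of the coded set is due to Ben Ovadia \cite{BO20}. Green functions go back to Perron \cite{Per}, and indefinite Lyapunov functions to Lewowicz \cite{Lew}. Minimal solutions are built as in queueing theory \cite{Loy}. Section \ref{s-symbolic} is a combinatorial form of the refinement of Sina\u{\i} and Bowen \cite{Sin,Bow75} and of Bowen's argument for finiteness of fibres \cite{Bow78}, see also \cite{Fri,Sar13}.

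\section{Preliminaries}\label{s-prelim}

We write $x=y\pm s$ for $|x-y|\leq s$, and $x=e^{\pm s}y$ for $e^{-s}y\leq x\leq e^sy$. Also, $s^\pm=\max\{\pm s,0\}$.

\defn{Topological Markov shift} Given a countable oriented graph, $\Sigma$ is the set of its paths $\un v=(v_n)_{n\in\Z}$ and $\sigma$ is the left shift. The distance is $\exp(-\min\{|n|:v_n\neq w_n\})$. If all degrees are finite, $\Sigma$ is locally compact. The \emph{recurrent set} $\Sigma^\#$ consists of the paths in which some symbol occurs at infinitely many positive times and some symbol occurs at infinitely many negative times.

\defn{Bowen property} A map $\pi$ on $\Sigma^\#$ has this property if there is a reflexive symmetric relation $\sim$ on the symbols, with each symbol related to finitely many others, s.t. $\pi(\un v)=\pi(\un w)$ iff $v_n\sim w_n$ for all $n$.

\defn{Natural extension} Let $\wh M$ be the set of sequences $\wh x=(x_n)_{n\in\Z}$ in $M\setminus\Sing$ with $f(x_n)=x_{n+1}$, and let $\wh f$ be the left shift. Put $\vt[\wh x]=x_0$ and $\wh d(\wh x,\wh y)=\sup_{n\leq0}2^nd(x_n,y_n)$. Each $f$--invariant probability measure $\mu$ with $\mu(\Sing)=0$ is the image under $\vt$ of a unique $\wh f$--invariant probability measure $\wh\mu$. This lift preserves ergodicity and entropy.

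\part{Proof of the main theorem}

Fix $\chi\geq0$. Replacing $\Omega(n)$ by $\sqrt n+\max_{j\leq n}\Omega(j)$, we assume that $\Omega$ is increasing and unbounded. Put
$$\ell=10/\beta,\qquad L=\ell+5.$$
We use one large constant $H$, which depends only on $a,\beta,\chi$. Every scale $q$ below is at most $e^{-H}$, so multiplicative constants can be absorbed by giving up one power of $q$.

\section{Pesin theory}

\subsection{The Green function}

\defn{The nonuniformly hyperbolic locus $\NUH$} It is the set of $\wh x\in\wh M$ s.t. for every $k\in\Z$ and $u\in T_{x_k}M$ there is exactly one sequence $g_n\in T_{x_n}M$ with
\begin{equation}\label{e-green}
g_{n+1}=df_{x_n}g_n+\delta_{n+1,k}\,u\quad(n\in\Z),\qquad\sum_{n\in\Z}e^{\chi|n|}\|g_n\|<\infty.
\end{equation}
Here $\delta$ is the Kronecker symbol. We write $g_n=G(n,k)u$. The set $\NUH$ is invariant, and each $G(n,k)$ is linear.

\defn{Lyapunov norm} For $\wh x\in\NUH$ and $u\in T_{x_0}M$, let $P_{\wh x}=G(0,0)$ and
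$$S_{\wh x}(u)=\sum_{n\geq0}e^{\chi n}\|G(n,0)u\|,\qquad U_{\wh x}(u)=\sum_{n<0}e^{\chi|n|}\|G(n,0)u\|,$$
$$|u|_{\wh x}=S_{\wh x}(u)+U_{\wh x}(u),\qquad K(\wh x)=1+\sup_{\|u\|=1}|u|_{\wh x}.$$
Note that $S_{\wh x},U_{\wh x}$ are seminorms and $\|P_{\wh x}u\|\leq S_{\wh x}(u)$.

\begin{lemma}\label{l-linear}
Let $\wh x\in\NUH$ and $A=df_{x_0}$. Write $P,S,U$ for the objects at $\wh x$, and $P',S',U'$ for those at $\wh f(\wh x)$.
\begin{enumerate}[{\rm(1)}]
\item $P$ is a projection, $U(Pu)=0$ and $S(u-Pu)=0$.
\item $e^\chi S'(Au)=S(u)-\|Pu\|$ and $e^{-\chi}U'(Au)=U(u)+\|u-Pu\|$.
\item $P'A=AP$, and $P,P'$ have the same rank.
\item $K(\wh x)\leq(2+e^\chi\|A\|)K(\wh f(\wh x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By uniqueness in (\ref{e-green}), setting the terms of $G(\cdot,0)u$ with $n<0$ equal to zero produces $G(\cdot,0)Pu$. This gives (1). Uniqueness also gives
$$G(n,0)u=G(n,1)Au+\delta_{n,0}\,u.$$
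Summing over $n\geq1$ and over $n\leq0$ proves (2). Summing over all $n$ gives $|u|_{\wh x}\leq\|u\|+e^\chi|Au|_{\wh f(\wh x)}$, hence (4). The case $n=1$ reads $AP=P'A$.

Thus $A$ maps $\ker P$ into $\ker P'$, and it does so injectively by (2). If $u'\in\ker P'$, then $0=G(1,1)u'=AG(0,1)u'+u'$. So $u'=Au$ for some $u$, and $u'=(I-P')Au=A(u-Pu)$. Hence the kernels have the same dimension.
\end{proof}

\subsection{Greedy recursions with a drift}

\defn{Drift} A \emph{drift} is a non-increasing $1$--Lipschitz function $\phi:[1,\infty)\to(0,\infty)$ that tends to zero and satisfies $\phi(s)-\phi(s+1)\geq2e^{-3s}$.

\medskip
The map $s\mapsto s+\phi(s)$ is then non-decreasing and $1$--Lipschitz. We use two drifts, $e^{-2s}$ and
$$\psi(s)=e^{-2s}+\sup_{n\geq1}\left(\tfrac{3\Omega(2n)}{n}-\tfrac12\big(s-\Omega(2n)\big)^+\right)^+.$$
The supremum is finite, non-increasing and $\frac12$--Lipschitz in $s$, and it tends to zero because $\Omega(2n)/n\to0$. If $s<\Omega(2n)$ then $n\psi(s)\geq3\Omega(2n)>2s$. Therefore
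\begin{equation}\label{e-psi}
n\psi(s)\leq2s\ \Longrightarrow\ s\geq\Omega(2n).
\end{equation}

Given a drift $\phi$ and sequences $\ve_n\in(0,1]$ and $h_n\geq1$, $n\in\Z$, consider the recursion
\begin{equation}\label{e-rec}
s_{n+1}=\max\{s_n+\phi(s_n)-\ve_n,\ h_{n+1}\}.
\end{equation}
A \emph{supersolution} is a real sequence that satisfies (\ref{e-rec}) with $\geq$ in place of $=$. Start the recursion from $s_{-N}=h_{-N}$. By monotonicity, the resulting values increase with $N$ and lie below every supersolution. So if a supersolution exists, they converge to a solution of (\ref{e-rec}) that lies below every supersolution. We call it the \emph{minimal solution}.

The next lemma says that errors in the recursion do not accumulate.

\begin{lemma}[Comparison lemma]\label{l-comp}
Let $\wt s_n\geq1$ and $\wt h_n=h_n\pm C$ satisfy
$$\wt s_{n+1}=\max\{\wt s_n+\phi(\wt s_n)-\ve_n,\ \wt h_{n+1}\}\pm e^{-3\wt s_n}\quad\text{for all }n\in\Z,$$
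and assume that $\liminf_{n\to-\infty}\wt s_n<\infty$. Then the minimal solution $(s_n)$ of {\rm(\ref{e-rec})} exists, and $|s_n-\wt s_n|\leq C+2$ for all $n$.
\end{lemma}

\begin{proof}
Since $\phi(\wt s_n)-e^{-3\wt s_n}\geq\phi(\wt s_n+C+1)$, the sequence $\wt s_n+C+1$ is a supersolution. Hence $(s_n)$ exists and $s_n\leq\wt s_n+C+1$.

Let $D_n=\wt s_n-s_n$, and suppose that $D_{n+1}>C+2$ for some $n$. Then $\wt s_{n+1}>\wt h_{n+1}+2$, so the maximum in the hypothesis is attained by its first term. Subtracting $s_{n+1}\geq s_n+\phi(s_n)-\ve_n$, we get
$$D_{n+1}\leq[\wt s_n+\phi(\wt s_n)]-[s_n+\phi(s_n)]+e^{-3\wt s_n}.$$
The right side is at most $D_n^++1$, so $D_n>1$. Hence $\phi(s_n)-\phi(\wt s_n)\geq\phi(\wt s_n-1)-\phi(\wt s_n)\geq2e^{-3\wt s_n}$, and the same inequality gives $D_n\geq D_{n+1}+e^{-3\wt s_n}$.

By induction this holds at all earlier times. Since $\wt s_n$ is bounded along a sequence $n\to-\infty$, it follows that $D_n\to\infty$ as $n\to-\infty$. But $D_n\leq\wt s_n$ is bounded along that sequence, a contradiction.
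\end{proof}

\subsection{The scale $q$ and the set $\NUH^\#$}

For $\wh x\in\NUH$, define
$$\ve(\wh x)=\frac1{64LK(\wh x)},\qquad h(\wh x)=H+\log K(\wh x)-\log r(x_0).$$
In this subsection a subscript $n$ denotes the value at $\wh f^n(\wh x)$.

\defn{Parameters $\tau,t,q$} Let $(\tau_n)$ and $(t_n)$ be the minimal solutions, when they exist, of
\begin{align}
\tau_{n+1}&=\max\{\tau_n+\psi(\tau_n)-\ve_n,\ h_{n+1}\},\label{e-tau}\\
t_n&=\max\{t_{n+1}+e^{-2t_{n+1}}-\ve_n,\ \tau_n\}.\label{e-t}
\end{align}
The second recursion is (\ref{e-rec}) in reversed time. Put $\tau(\wh x)=\tau_0$, $t(\wh x)=t_0$ and $q(\wh x)=e^{-t_0}$.

\defn{The set $\NUH^\#$} It is the set of $\wh x\in\NUH$ for which both solutions exist and $\liminf t_n<\infty$, both as $n\to+\infty$ and as $n\to-\infty$.

\medskip
This set is invariant. Since $t\geq\tau\geq h$, on $\NUH^\#$ we have
\begin{equation}\label{e-q}
K\leq e^{-H}q^{-1},\qquad r(x_0)\geq e^Hq,\qquad\ve\geq q.
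\end{equation}

\begin{lemma}\label{l-slow}
If $\wh x\in\NUH^\#$ then $|t(\wh f(\wh x))-t(\wh x)|\leq\ve(\wh x)$.
\end{lemma}

\begin{proof}
By (\ref{e-t}), $t_0\geq t_1-\ve_0$. By (\ref{e-tau}), $h_0\leq\tau_0\leq\tau_1+\ve_0\leq t_1+\ve_0$. Thus $\ve_0\geq e^{H-h_0}/(64L)\geq e^{-2t_1}$, and both terms in the maximum defining $t_0$ are at most $t_1+\ve_0$.
\end{proof}

\begin{proposition}\label{p-measure}
If $\mu$ is ergodic, adapted and $\chi$--hyperbolic, then $\wh\mu$--a.e. point belongs to $\NUH^\#$.
\end{proposition}

\begin{proof}
By (H3), $\|df_x\|\leq\max\{r(x)^{-1},r(f(x))^{-1}\}$, so $\log^+\|df\|\in L^1(\mu)$. We use the semi-invertible Oseledets theorem \cite[Theorem 4.1]{FLQ}. It states that a matrix cocycle over an invertible ergodic base, with $\log^+$ of its norm integrable, has a measurable splitting into subspaces on which all nonzero vectors have a common forward exponent in $[-\infty,\infty)$. Each subspace is mapped into the corresponding one, and onto it if the exponent is finite. Grouping the subspaces, we get $T_{x_0}M=E^s_{\wh x}\oplus E^u_{\wh x}$, with exponents $<-\chi$ on $E^s$ and $>\chi$ on $E^u$.

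The restriction $df|_{E^u}$ is invertible. The function $\log|\det df|_{E^u}|$ has integrable positive part, and its Birkhoff averages converge to the sum of the exponents on $E^u$, which is finite. So it is integrable. For an invertible $k\times k$ matrix we have $\|A^{-1}\|\leq\|A\|^{k-1}/|\det A|$, hence $\log^+\|(df|_{E^u})^{-1}\|$ is integrable. By the invertible Oseledets theorem, vectors of $E^u$ decay in the past with exponent $<-\chi$.

Given $u=u^s+u^u\in T_{x_k}M$, let $g_n$ be the forward iterate of $u^s$ for $n\geq k$, and minus the backward iterate of $u^u$ inside $E^u$ for $n<k$. This solves (\ref{e-green}). The difference $(\xi_n)$ of two solutions is an orbit of $df$ that tends to zero in both directions. Decay in the future forces $\xi_n\in E^s$ for all $n$. Then $\|\xi_k\|\leq C(\wh f^n(\wh x))\|\xi_n\|$ for $n<k$, where $C=\sup_{j\geq0}\|df^j|_{E^s}\|$ is finite and measurable. Letting $n\to-\infty$ along times at which $C$ is bounded gives $\xi_k=0$. Thus a.e. point is in $\NUH$, and $K$ is measurable on a set of full measure.

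Recall a standard fact: if $\varphi$ is finite and measurable and $(\varphi-\varphi\circ\wh f)^+\in L^1(\wh\mu)$, then $\varphi(\wh f^n(\wh x))=o(|n|)$ a.e. Indeed, the forward and backward Birkhoff averages of $\varphi-\varphi\circ\wh f$ converge in $[-\infty,\infty)$, and by recurrence the limits are zero. By Lemma \ref{l-linear}(4) this applies to $\log K$. Together with adaptedness, it gives $h_n=o(|n|)$ a.e.

Choose $s_*\geq1$ with $\psi(s_*)<\int\ve\,d\wh\mu$. By the Birkhoff theorem,
$$s_n=\sup_{k\leq n}\Big[\max\{h_k,s_*\}+\sum_{k\leq j<n}(\psi(s_*)-\ve_j)\Big]$$
is finite a.e. Since $s_n\geq s_*$, it is a supersolution of (\ref{e-tau}). So $\tau$ exists a.e., and it is measurable as a limit of iterates. As $\tau-\tau\circ\wh f\leq1$, we get $\tau_n=o(|n|)$ a.e. The same construction in reversed time shows that $t$ exists a.e. and is measurable. The Poincar\'e recurrence theorem concludes the proof.
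\end{proof}

\section{Coarse graining}

\defn{Record} Let $\wh x\in\NUH^\#$ with $x_0\in B(z,r(z))$, and let $J$ be the derivative of $\Psi_z$ at $\Psi_z^{-1}(x_0)$. The \emph{record of $\wh x$ at $z$} is
$$\big(t(\wh x),\ \tau(\wh x),\ h(\wh x),\ K(\wh x),\ \ve(\wh x),\ J^{-1}P_{\wh x}J,\ S_{\wh x}\circ J,\ U_{\wh x}\circ J\big).$$
Two records are \emph{$\eta$--close} if all their entries differ by at most $\eta$. The last three entries are compared uniformly on the unit ball of $\R^m$.

\begin{proposition}\label{p-coarse}
There is a countable partition $\mathscr A$ of $\NUH^\#$ with the following properties. To each $v\in\mathscr A$ are attached a point $z_v\notin\Sing$ and the record $(t_v,\tau_v,h_v,K_v,\ve_v,P_v,S_v,U_v)$ at $z_v$ of one element of $v$. Putting $q_v=e^{-t_v}$:
\begin{enumerate}[{\rm(1)}]
\item {\sc Discreteness:} For every $s$, the set $\{v:t_v\leq s\}$ is finite.
\item {\sc Smallness:} $r(z_v)\geq e^{H-1}q_v$. Every $\wh x\in v$ satisfies $d(x_0,z_v)<q_v^L$, and its record at $z_v$ is $q_v^L$--close to the record of $v$.
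\end{enumerate}
\end{proposition}

\begin{proof}
For an integer $j\geq1$, let $X_j=\{\wh x\in\NUH^\#:j\leq t(\wh x)<j+1\}$ and $\eta_j=e^{-L(j+1)}$. By (\ref{e-q}), $r\geq e^{H-j-1}$ on $\vt[X_j]$. By (H1), finitely many balls $B(z,\eta_j)$ with $z\in\vt[X_j]$ cover $\vt[X_j]$. Split $X_j$ into finitely many disjoint sets, each lying over one of these balls. On such a set, all entries of the records at $z$ are bounded by (\ref{e-q}) and (H2). By the Arzel\`a--Ascoli theorem, we can split it into finitely many pieces within which records are $\eta_j$--close. The nonempty pieces, for all $j$, form $\mathscr A$.
\end{proof}

Write $\Psi_v=\Psi_{z_v}$ and $|u|_v=S_v(u)+U_v(u)$. For elements of $v$, (H2) gives $\|Ju\|=e^{\pm q_v^{L-1}}\|u\|$. Hence
\begin{equation}\label{e-Kv}
\|P_v\|\leq2K_v,\qquad|u|_v\leq2K_v\|u\|,\qquad\sup_{\|u\|=1}|u|_v=e^{\pm q_v^{L-1}}(K_v-1).
\end{equation}

\defn{Edges and chains} We draw an edge $v\to w$ if $\wh f(v)\cap w\neq\emptyset$. Let $\Sigma_0$ be the resulting TMS, and call its elements \emph{chains}.

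\begin{lemma}\label{l-edge}
Let $v\to w$, and write $q=q_v$.
\begin{enumerate}[{\rm(1)}]
\item $|t_w-t_v|\leq2\ve_v$, and
\begin{align*}
\tau_w&=\max\{\tau_v+\psi(\tau_v)-\ve_v,\ h_w\}\pm q^7,\\
t_v&=\max\{t_w+e^{-2t_w}-\ve_v,\ \tau_v\}\pm q^7.
\end{align*}
\item $F=\Psi_w^{-1}\circ f\circ\Psi_v$ is defined on $B[q^2]$, and $\|F(0)\|\leq q^{L-2}$.
\item $P_v$ and $P_w$ have the same rank.
\item Let $\mathscr L_{v,w}$ be the closed convex hull of $\{dF_\xi:\|\xi\|\leq q^\ell\}$. For all $A\in\mathscr L_{v,w}$ and $u\in\R^m$,
\begin{align}
e^{\chi}S_w(Au)&=S_v(u)-\|P_vu\|\pm q^7\|u\|,\label{e-S}\\
e^{-\chi}U_w(Au)&=U_v(u)+\|u-P_vu\|\pm q^7\|u\|.\label{e-U}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\wh x\in v$ with $\wh f(\wh x)\in w$. Lemma \ref{l-slow} first gives $|t_w-t_v|\leq1$, so that $q_w=e^{\pm1}q$. Then (1) follows from Lemma \ref{l-slow}, (\ref{e-tau}) and (\ref{e-t}) at $\wh x$, because replacing the true values by the records costs $O(q^L)$, and $\ve_v\geq q$.

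Both $r(z_v)$ and $r(z_w)$ are at least $q$, and the point $x_0$ shows that (H3) applies. So on $B[q^2]$ the norm and the H\"older constant of $dF$ are at most $q^{-1}$. For $\zeta=\Psi_v^{-1}(x_0)$ we have $\|\zeta\|<q^L$ and $\|F(\zeta)\|<q_w^L$, which gives (2). Part (3) follows from Lemma \ref{l-linear}(3), since projections at distance less than $1$ have the same rank.

Let $A_*=dF_\zeta$. Then $\|A-A_*\|\leq q^{-1}(2q^\ell)^\beta\leq2q^9$. By Lemma \ref{l-linear}(2), the identities in (4) hold with no error if we use $A_*$, the records of $\wh x$ and $\wh f(\wh x)$, and the norm $\|J\cdot\|$ on the right side. Passing to the records of $v$ and $w$ costs $O(q^{L-1})\|u\|$. Passing to the euclidean norm costs $O(q^{L-1}K_v)\|u\|$. Passing from $A_*$ to $A$ costs $O(q^9K_w)\|u\|$. By (\ref{e-q}), the total is $O(q^8)\|u\|$.
\end{proof}

By part (1) and discreteness, all degrees in the graph of $\Sigma_0$ are finite.

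\section{Shadowing}

Fix a chain $\un v$. From now on, a subscript $n$ refers to the symbol $v_n$, and $F_n,\mathscr L_n$ refer to the edge $v_n\to v_{n+1}$. Define
$$\gamma_n=\frac1{16K_n}=4L\ve_n,\qquad E(n,k)=\sum_{\min\{n,k\}\leq j<\max\{n,k\}}\gamma_j,\qquad W(n,k)=e^{\chi|n-k|+E(n,k)}.$$
By Lemma \ref{l-edge}(1),
\begin{equation}\label{e-slow}
L|t_n-t_k|\leq\tfrac12E(n,k).
\end{equation}
We will also use that
\begin{equation}\label{e-six}
\sum_{k\in\Z}\gamma_ke^{-E(n,k)/2}\leq6.
\end{equation}
Indeed, the $k$--th term is at most $4(e^{-E(n,k)/2}-e^{-E(n,k+1)/2})$ if $k\geq n$, and at most $2(e^{-E(n,k+1)/2}-e^{-E(n,k)/2})$ if $k<n$.

\subsection{A Lyapunov function}

Let $V_n=U_n-S_n$.

\begin{lemma}\label{l-V}
Let $A\in\mathscr L_n$ and $u'=Au$. For both choices of sign,
\begin{equation}\label{e-V}
e^{\pm\chi}V_{n+1}(u')\geq V_n(u)+\tfrac12\|u\|.
\end{equation}
Moreover:
\begin{enumerate}[{\rm(a)}]
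\item If $V_n(u)\geq0$, then $V_{n+1}(u')\geq e^{\chi+\gamma_n}\big(V_n(u)+\frac18\|u\|\big)$.
\item If $V_{n+1}(u')\leq0$, then $-V_n(u)\geq e^{\chi+\gamma_n}|V_{n+1}(u')|+\frac18\|u\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For both signs, $e^{\pm\chi}V_{n+1}\geq e^{-\chi}U_{n+1}-e^\chi S_{n+1}$. By (\ref{e-S}) and (\ref{e-U}), the value of the right side at $u'$ is at least $V_n(u)+(1-2q_n^7)\|u\|$. This proves (\ref{e-V}).

By (\ref{e-Kv}), $\frac14\|u\|\geq2\gamma_n|V_n(u)|$. In case (a), (\ref{e-V}) therefore gives $e^{-\chi}V_{n+1}(u')\geq(1+2\gamma_n)V_n(u)+\frac14\|u\|$. In case (b), it gives $V_n(u)\leq0$ and $(1-2\gamma_n)|V_n(u)|\geq e^\chi|V_{n+1}(u')|+\frac14\|u\|$. Now use $e^{\gamma_n}\leq1+2\gamma_n\leq2$ and $1-2\gamma_n\leq e^{-\gamma_n}$.
\end{proof}

\begin{lemma}\label{l-window}
Let $A_n\in\mathscr L_n$ and $b_{n+1}\in\R^m$ for $-N\leq n<N$. The system
$$g_{n+1}=A_ng_n+b_{n+1}\quad(-N\leq n<N),\qquad P_{-N}g_{-N}=0,\qquad P_Ng_N=g_N$$
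has a unique solution. If $b_n=0$ for all $n\neq k$, then
$$\sum_{-N\leq n<N}W(n,k)\|g_n\|\leq8|b_k|_k.$$
\end{lemma}

\begin{proof}
Consider a solution with $b_n=0$ for $n\neq k$. By Lemma \ref{l-linear}(1), $V_{-N}(g_{-N})\geq0$ and $V_N(g_N)\leq0$. Iterating (a) from $-N$ up to $k$, and (b) from $N$ down to $k$, we get
$$V_k(g_k-b_k)\geq\tfrac18\sum_{-N\leq n<k}W(n,k)\|g_n\|,\qquad-V_k(g_k)\geq\tfrac18\sum_{k\leq n<N}W(n,k)\|g_n\|.$$
The two left sides add up to at most $|b_k|_k$, which proves the estimate. In particular, the homogeneous system has only the zero solution. Since $P_{-N}$ and $P_N$ have the same rank, there are as many equations as unknowns, and so a solution always exists.
\end{proof}

\subsection{The first coding}

We say that $\wh y\in\wh M$ \emph{follows} $\un v$ at time $n$ if $d(y_n,z_n)\leq q_n^\ell$.

\begin{proposition}\label{p-shadow}
There is $C_0=C_0(\chi)$ s.t. the following holds for every chain $\un v$.
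\begin{enumerate}[{\rm(1)}]
\item {\sc Existence:} There is $\wh y\in\wh M$ with $d(y_n,z_n)\leq q_n^{\ell+1}$ for all $n$.
\item {\sc Expansiveness:} If $N\geq1$ and $\wh y,\wh y'$ follow $\un v$ at all times $|n|\leq N$, then $d(y_0,y_0')\leq C_0e^{-\chi N-\Omega(2N)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix $N$, and let $\mathcal B$ be the compact convex set of $(\xi_n)_{-N\leq n<N}$ with $\|\xi_n\|\leq q_n^{\ell+1}$. For $\xi\in\mathcal B$, solve the system of Lemma \ref{l-window} with
$$A_n=\int_0^1(dF_n)_{s\xi_n}\,ds,\qquad b_{n+1}=F_n(0).$$
The solution $g$ depends continuously on $\xi$. By Lemma \ref{l-edge}(2) and (\ref{e-q}), $|b_k|_k\leq q_k^{L-3}=q_k\,q_k^{\ell+1}$. Also $q_k\leq16e^{-H}\gamma_k$. By superposition, (\ref{e-slow}) and (\ref{e-six}),
$$\|g_n\|\leq8\sum_ke^{-E(n,k)}q_k\,q_k^{\ell+1}\leq128e^{-H}q_n^{\ell+1}\sum_k\gamma_ke^{-E(n,k)/2}\leq q_n^{\ell+1}$$
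for $-N\leq n<N$. By the Brouwer theorem, the map $\xi\mapsto(g_n)_{-N\leq n<N}$ has a fixed point in $\mathcal B$. Since $F_n(\xi_n)=A_n\xi_n+b_{n+1}$, the fixed point satisfies $\xi_{n+1}=F_n(\xi_n)$ for $-N\leq n<N-1$. Let $N\to\infty$ along a subsequence for which every coordinate converges, and put $y_n=\Psi_n(\xi_n)$.

\medskip\noindent
(2) Let $\xi_n=\Psi_n^{-1}(y'_n)-\Psi_n^{-1}(y_n)$. Then $\xi_{n+1}=A_n\xi_n$ for some $A_n\in\mathscr L_n$, and $|V_n(\xi_n)|\leq4K_nq_n^\ell\leq q_n$. By (\ref{e-V}), followed by (a) and (b),
$$\tfrac12\|\xi_0\|\leq V_1(\xi_1)^++V_0(\xi_0)^-\leq\frac{q_N}{W(1,N)}+\frac{q_{-N}}{W(-N,0)}\leq e^{\chi+1}e^{-\chi N}(e^{-s_+}+e^{-s_-}),$$
where $s_\pm=t_{\pm N}+E(0,\pm N)$.

Fix a sign and write $s=s_\pm$. For $n$ between $0$ and $\pm N$ we have $0\leq\tau_n\leq t_n\leq s$, by (\ref{e-slow}). Hence Lemma \ref{l-edge}(1) gives $\tau_{n+1}-\tau_n\geq\psi(s)-\gamma_n$ on each of the $N$ edges of this interval. Summing, $N\psi(s)\leq s+E(0,\pm N)\leq2s$. By (\ref{e-psi}), $s\geq\Omega(2N)$. Finally, $d(y_0,y_0')\leq e\|\xi_0\|$ by (H2).
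\end{proof}

\defn{The map $\pi_0:\Sigma_0\to\wh M$} Let $\pi_0(\un v)$ be the orbit that follows $\un v$ at all times. It exists by part (1), and it is unique by part (2) applied to the shifts of $\un v$.

\begin{proposition}\label{p-pi0}
We have $\pi_0\circ\sigma=\wh f\circ\pi_0$. Moreover:
\begin{enumerate}[{\rm(1)}]
\item There is $C_1$ s.t. if $v_k=w_k$ for $|k|\leq n$, then $\wh d(\pi_0(\un v),\pi_0(\un w))\leq\omega_n:=C_1e^{-\kappa n-\Omega(n)}$.
\item Every $\wh x\in v\in\mathscr A$ equals $\pi_0(\un v)$ for some $\un v\in\Sigma_0^\#$ with $v_0=v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Equivariance follows from uniqueness. For (1), we may assume $n\geq1$. If $0\leq j\leq n/2$, apply Proposition \ref{p-shadow}(2) at time $-j$ with $N=n-j\geq n/2$. The coordinates of index $-j$ are then within $C_0e^{-\chi n/2-\Omega(n)}$. The coordinates with $j>n/2$ contribute at most $2^{-n/2}=O(e^{-n/4-\Omega(n)})$ to $\wh d$.

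For (2), let $v_n$ be the element of $\mathscr A$ that contains $\wh f^n(\wh x)$. Then $\un v$ is a chain, and $\wh x$ follows it. It is recurrent by discreteness and the definition of $\NUH^\#$.
\end{proof}

\section{The inverse problem}

We now compare the records of a recurrent chain with the true parameters of the orbit that follows it.

\begin{theorem}[Inverse theorem]\label{t-inverse}
If $\un v\in\Sigma_0^\#$ then $\wh y=\pi_0(\un v)$ belongs to $\NUH^\#$, and for all $n\in\Z$:
\begin{enumerate}[{\rm(1)}]
\item $K(\wh f^n(\wh y))=(1\pm q_n^6)K_n$.
\item $t(\wh f^n(\wh y))=t_n\pm5$.
\end{enumerate}
\end{theorem}

Let $A_n\in\mathscr L_n$ and $J_n$ be the derivatives of $F_n$ and $\Psi_n$ at $\Psi_n^{-1}(y_n)$. Then $df_{y_n}J_n=J_{n+1}A_n$, and $\|J_nu\|=(1\pm q_n^7)\|u\|$ by (H2). So we can study (\ref{e-green}) with the matrices $A_n$ in place of $df_{y_n}$. By recurrence, $K_n$ is bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$.

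\subsection{Proof that $\wh y\in\NUH$}

Fix $k$ and $u$. Apply Lemma \ref{l-window} with $b_n=\delta_{n,k}u$, and let $N\to\infty$ along a subsequence. We obtain a solution of $g_{n+1}=A_ng_n+\delta_{n+1,k}u$ on $\Z$ with
\begin{equation}\label{e-Wsum}
\sum_{n\in\Z}W(n,k)\|g_n\|\leq8|u|_k.
\end{equation}
For uniqueness, let $\xi_{n+1}=A_n\xi_n$ with $\xi_n\to0$ as $|n|\to\infty$. Then $V_n(\xi_n)\to0$ along a subsequence in each direction. By Lemma \ref{l-V}(a), a positive value of $V_n(\xi_n)$ could not decrease in the future. By (b), a negative value could not increase in the past. So $V_n(\xi_n)=0$ for all $n$, and (\ref{e-V}) gives $\xi=0$.

\subsection{Control of $K$}

It suffices to prove (1) for $n=0$. Let $g$ be the solution above with $k=0$, and put $g_0'=g_0-u=A_{-1}g_{-1}$. Define
$$\mathcal E_+=\sum_{n\geq0}q_n^7e^{\chi n}\|g_n\|,\qquad\mathcal E_-=\sum_{n<0}q_n^7e^{\chi|n|}\|g_n\|,\qquad\mathcal E=\mathcal E_++\mathcal E_-.$$
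By (\ref{e-slow}), $q_n^7\leq q_0^7e^{E(n,0)}$. Hence (\ref{e-Wsum}) gives $\mathcal E\leq8q_0^7|u|_0$.

Apply (\ref{e-S}) and (\ref{e-U}) to $g_n$ and $A_n$, multiply by $e^{\chi|n|}$, and sum. The sums below telescope. Their boundary terms at infinity vanish along the times at which $K_n$ is bounded, because $e^{\chi|n|}\|g_n\|\to0$. Summing over $n\geq0$, and using $e^{-\chi}U_{n+1}\leq e^\chi U_{n+1}$ in (\ref{e-U}), we get
$$\sum_{n\geq0}e^{\chi n}\|P_ng_n\|=S_0(g_0)\pm\mathcal E_+,\qquad U_0(g_0)+\sum_{n\geq0}e^{\chi n}\|g_n-P_ng_n\|\leq\mathcal E_+.$$
Summing over $n<0$, and using $e^{-\chi}S_{n+1}\leq e^\chi S_{n+1}$ in (\ref{e-S}), we get
$$\sum_{n<0}e^{\chi|n|}\|g_n-P_ng_n\|=U_0(g_0')\pm\mathcal E_-,\qquad S_0(g_0')+\sum_{n<0}e^{\chi|n|}\|P_ng_n\|\leq\mathcal E_-.$$
Therefore $\sum_ne^{\chi|n|}\|g_n\|=S_0(g_0)+U_0(g_0')\pm2\mathcal E$. Since $u=g_0-g_0'$, the two inequalities also give $S_0(g_0)=S_0(u)\pm\mathcal E_-$ and $U_0(g_0')=U_0(u)\pm\mathcal E_+$. Passing to the Riemannian norm costs one more $\mathcal E$, so
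$$|J_0u|_{\wh y}=\sum_{n\in\Z}e^{\chi|n|}\|J_ng_n\|=|u|_0\pm4\mathcal E=(1\pm32q_0^7)|u|_0.$$
Taking the supremum over $u$ and using (\ref{e-Kv}) proves (1).

\subsection{Control of $t$ and proof that $\wh y\in\NUH^\#$}

By part (1), $\ve(\wh f^n(\wh y))=\ve_n\pm q_n^6$. Let $\wh x$ be the element of $v_n$ that defines its record. Then $d(x_0,y_n)\leq2q_n^\ell$, while $\rho(x_0)\geq q_n$. So $\rho(y_n)=(1\pm2q_n^9)\rho(x_0)$, and with part (1) this gives $h(\wh f^n(\wh y))=h_n\pm1$.

Hence the two recursions of Lemma \ref{l-edge}(1) remain valid with $\ve_n$ replaced by $\ve(\wh f^n(\wh y))$, with errors at most
$$2q_n^6\leq\min\{e^{-3\tau_n},e^{-3t_{n+1}}\}.$$
Apply Lemma \ref{l-comp} to $(\tau_n)$ with $C=1$, using the recurrence of $\un v$ in the past. It shows that $\tau(\wh f^n(\wh y))$ exists and equals $\tau_n\pm3$. Apply it again to $(t_n)$ in reversed time with $C=3$, using the recurrence in the future. It shows that $t(\wh f^n(\wh y))$ exists and equals $t_n\pm5$. As $\un v$ is recurrent, $\wh y\in\NUH^\#$. Theorem \ref{t-inverse} is proved.\qed

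\section{Symbolic dynamics}\label{s-symbolic}

\subsection{A locally finite cover}

\defn{The cover} A \emph{code} of $\wh x$ is a chain $\un v\in\Sigma_0^\#$ with $\pi_0(\un v)=\wh x$. For $v\in\mathscr A$, let $Z(v)$ be the set of points that have a code with $v_0=v$. Write $v\sim w$ if $Z(v)\cap Z(w)\neq\emptyset$.

\medskip
By Proposition \ref{p-pi0}(2) and Theorem \ref{t-inverse}, the sets $Z(v)$ are nonempty and their union is $\NUH^\#$. Two paths indexed by the same set are called \emph{related} if $v_n\sim w_n$ at every index.

\begin{lemma}\label{l-bowen0}
Each symbol is related to finitely many others. Two recurrent chains are related iff they are codes of the same point.
\end{lemma}

\begin{proof}
If $v\sim w$ then $|t_v-t_w|\leq10$ by Theorem \ref{t-inverse}, and the first claim follows from discreteness. Codes of the same point are clearly related. Conversely, let $\un v,\un w\in\Sigma_0^\#$ be related, and let $\wh y=\pi_0(\un w)$. By Proposition \ref{p-shadow}(1), applied to a point of $Z(v_n)\cap Z(w_n)$ and to $\wh y$,
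$$d(y_n,z_{v_n})\leq q_{v_n}^{\ell+1}+2q_{w_n}^{\ell+1}\leq3e^{10(\ell+1)}q_{v_n}^{\ell+1}\leq q_{v_n}^\ell.$$
Thus $\wh y$ follows $\un v$ at all times, and $\wh y=\pi_0(\un v)$.
\end{proof}

\subsection{A countable Markov partition}

A \emph{past} is a path $(v_n)_{n\leq0}$ in which some symbol occurs infinitely often. A \emph{future} is defined likewise for $n\geq0$. The past and future of $\un v\in\Sigma_0^\#$ are denoted $\un v^-$ and $\un v^+$. If $v_0=w_0$, gluing gives a recurrent chain $\un v^-\un w^+$. By the definition of $\sim$:
\begin{itemize}
\item[$(*)$] If $v\sim w$, there are related pasts ending at $v,w$ and related futures starting at $v,w$.
\end{itemize}

Let $I(\wh x)=\{v:\wh x\in Z(v)\}$. For $\un v\in\Sigma_0^\#$, let $\mathcal N^-(\un v)$ be the set of zeroth symbols of the pasts related to $\un v^-$. Define $\mathcal N^+(\un v)$ in the same way with futures. The \emph{state} of $\un v$ is the triple $(v_0,\mathcal N^-(\un v),\mathcal N^+(\un v))$.

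\begin{lemma}\label{l-state}
Let $\un v,\un v'\in\Sigma_0^\#$.
\begin{enumerate}[{\rm(1)}]
\item $\mathcal N^-(\sigma\un v)$ is determined by $\mathcal N^-(\un v)$ and $v_1$. Similarly, $\mathcal N^+(\sigma^{-1}\un v)$ is determined by $\mathcal N^+(\un v)$ and $v_{-1}$.
\item $\mathcal N^-(\un v)\cap\mathcal N^+(\un v)=I(\pi_0(\un v))$.
\item If $\un v,\un v'$ are codes of the same point and $v_0=v_0'$, then they have the same state.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $\mathcal N^-(\sigma\un v)$ is the set of $w\sim v_1$ that receive an edge from $\mathcal N^-(\un v)$. Part (2) follows by gluing, from Lemma \ref{l-bowen0}.

For (3), let $\un w^-$ be a past related to $\un v^-$. By $(*)$, there are related futures $\un w^+$ and $\un p^+$ starting at $w_0$ and $v_0$. The chain $\un v^-\un p^+$ is related both to $\un w^-\un w^+$ and to $(\un v')^-\un p^+$. So these three chains are codes of one point, and $\un w^-$ is related to $(\un v')^-$. By symmetry $\mathcal N^-(\un v)=\mathcal N^-(\un v')$. The argument for $\mathcal N^+$ is the same.
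\end{proof}

\defn{Types} The \emph{type} $R(\wh x)$ of $\wh x\in\NUH^\#$ is the set of states of all its codes. The \emph{itinerary} of $\wh x$ is $(R(\wh f^n(\wh x)))_{n\in\Z}$. For a type $R=R(\wh x)$, let $I(R)=I(\wh x)$ be the set of first entries of its states.

\medskip
The elements of $I(R)$ are pairwise related. By Lemma \ref{l-bowen0}, each $I(R)$ is finite, and each symbol lies in $I(R)$ for only finitely many types $R$. So the types define a countable partition of $\NUH^\#$.

\begin{proposition}[Markov property]\label{p-markov}
If $R(\wh x)=R(\wh y)$, there is $\wh z\in\NUH^\#$ whose itinerary agrees with that of $\wh x$ for $n\leq0$ and with that of $\wh y$ for $n\geq0$.
\end{proposition}

\begin{proof}
Let $R$ be the common type. Consider the chains $\un v^-\un w^+$, where $\un v$ is a code of $\wh x$, $\un w$ is a code of $\wh y$, and $v_0=w_0$. Every code of $\wh x$ and every code of $\wh y$ occurs in such a pair. These chains are pairwise related, so they are codes of one point $\wh z$.

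By Lemma \ref{l-state}(3), $R$ contains exactly one state with first entry $v_0$. So $\un v$ and $\un w$ have the same state, which is then also the state of $\un v^-\un w^+$. By Lemma \ref{l-state}(2), $I(\wh z)=I(R)$. By Lemma \ref{l-state}(3) again, $R(\wh z)=R$.

Next, the codes of $\wh y$ and the codes of $\wh z$ have the same set of futures. One inclusion holds by construction. For the other, let $\un p$ be a code of $\wh z$, and choose a code $\un w$ of $\wh y$ with $w_0=p_0$. Then $\un p^+$ and $\un w^+$ are futures of codes of $\wh z$, so they are related. Hence $\un w^-\un p^+$ is a code of $\wh y$.

Finally, let $\un p$ be a code of a point of type $R$. By Lemma \ref{l-state}(1) and (3), the state of $\sigma^n\un p$ for $n\geq0$ is determined by $R$ and $\un p^+$. Therefore $R(\wh f^n(\wh z))=R(\wh f^n(\wh y))$ for $n\geq0$. The case $n\leq0$ is symmetric.
\end{proof}

\subsection{A finite-to-one Markov extension}

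Let $\Sigma$ be the TMS whose vertices are the types and whose edges are the pairs $R(\wh x)\to R(\wh f(\wh x))$. If $R\to R'$, some edge of $\Sigma_0$ goes from $I(R)$ to $I(R')$. So all degrees are finite, and $\Sigma$ is locally compact. By Proposition \ref{p-markov} and induction, every finite path of types is part of an itinerary.

A \emph{lift} of $\un R\in\Sigma$ is a chain $\un v\in\Sigma_0$ with $v_n\in I(R_n)$ for all $n$. Each $v\in I(R_0)$ is the zeroth symbol of a lift. Indeed, realize $R_{-N},\ldots,R_N$ by a point, take a code of this point through $v$, and let $N\to\infty$ using a diagonal argument. Since the sets $I(R)$ are finite, lifts of recurrent paths are recurrent.

Suppose that $R_k=R'_k$ for $|k|\leq n$, and let $\un v,\un v'$ be lifts of $\un R,\un R'$. Then $v_k\sim v'_k$ for $|k|\leq n$. By $(*)$, we can change both chains outside $[-n,n]$ to obtain related recurrent chains, and these have the same image. By Proposition \ref{p-pi0}(1),
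\begin{equation}\label{e-mod}
\wh d(\pi_0(\un v),\pi_0(\un v'))\leq2\omega_n.
\end{equation}
Since $\omega_n\to0$, all lifts of one path have the same image.

\defn{The map $\pi:\Sigma\to\wh M$} Let $\pi(\un R)=\pi_0(\un v)$, where $\un v$ is any lift of $\un R$.

\begin{proof}[Proof of Theorem \ref{t-main}]
Part (1) is clear, and part (4) is (\ref{e-mod}).

\medskip\noindent
(3) Lifts of recurrent paths are recurrent, so $\pi[\Sigma^\#]\subset\NUH^\#$. If $\wh x\in\NUH^\#$, any code of $\wh x$ is a lift of its itinerary. So $\pi$ maps the itinerary to $\wh x$. The itinerary is recurrent, because each symbol belongs to $I(R)$ for finitely many $R$. This proves surjectivity.

Write $R\sim R'$ if every element of $I(R)$ is related to every element of $I(R')$. This relation is reflexive and symmetric, and $N(R):=\#\{R':R'\sim R\}$ is finite. Let $\un R,\un R'\in\Sigma^\#$. If $R_n\sim R'_n$ for all $n$, then their lifts are related, so $\pi(\un R)=\pi(\un R')$. Conversely, suppose that both have image $\wh x$. There is a lift through each symbol of $I(R_n)$ and of $I(R'_n)$, so both sets are contained in $I(\wh f^n(\wh x))$. Hence $R_n\sim R'_n$. This is the Bowen property.

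\medskip\noindent
{\sc Claim:} If $\un R,\un R'\in\Sigma^\#$ have the same image and agree at two times $i<j$, then they agree on $[i,j]$.

\medskip
Take a point $\wh y$ whose itinerary agrees with $\un R$ on $[i,j]$. Applying Proposition \ref{p-markov} at times $i$ and $j$, we find $\wh y'$ whose itinerary agrees with $\un R'$ on $[i,j]$ and with the itinerary of $\wh y$ elsewhere. The two itineraries are recurrent and related at every time. By the Bowen property $\wh y=\wh y'$, so they are equal. This proves the claim.

Now let $\un R\in\Sigma^\#$ take the value $R_-$ at infinitely many negative times and the value $R_+$ at infinitely many positive times. Consider finitely many distinct recurrent paths with image $\pi(\un R)$. Choose $i<0<j$ with $R_i=R_-$ and $R_j=R_+$ s.t. these paths are pairwise distinct on $[i,j]$. By the claim, they are distinguished by their symbols at times $i$ and $j$. By the Bowen property, there are at most $N(R_-)N(R_+)$ of them.

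\medskip\noindent
(2) The set $\NUH^\#$ is the image of the Borel set $\Sigma^\#$ under a finite-to-one continuous map, so it is Borel by the Lusin--Novikov theorem. Almost every ergodic component of an adapted $\chi$--hyperbolic measure is adapted and $\chi$--hyperbolic. Now apply Proposition \ref{p-measure}.

\medskip\noindent
(5) For a $\sigma$--invariant probability measure, almost every $\un R$ is recurrent and returns to $R_0$ with positive frequency. Let $\wh x=\pi(\un R)$, and fix $v\in I(R_0)$. At each return time $n$ we have $\wh f^n(\wh x)\in Z(v)$, so $K(\wh f^n(\wh x))\leq2K_v$ by Theorem \ref{t-inverse}. Hence there is $\theta>0$ s.t. $\sum_{0\leq j<n}K(\wh f^j(\wh x))^{-1}\geq\theta n$ for large $n$.

We use Lemma \ref{l-linear} and its notation. If $u=Pu$, then $Au=P'Au$ and $\|u\|\leq S(u)$, while $S'(Au)\leq e^{-\chi}(1-1/K)S(u)$. Iterating, the exponent of $u$ is at most $-\chi-\theta$. For every $u$ we have $U(u)=U(u-Pu)\leq K\|u-Pu\|$, so $U'(Au)\geq e^\chi(1+1/K)U(u)$. If $u\neq Pu$, then moreover $U'(Au)>0$. Iterating, and using $U\leq K\|\cdot\|$ at the return times, the exponent of $u$ is at least $\chi+\theta/2$.
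\end{proof}

\part{Applications}

We use two standard facts, see \cite[Section 13]{Sar13}. An invariant probability measure carried by $\NUH^\#$ lifts to $\Sigma^\#$, by averaging over the finite fibres, and an ergodic measure has an ergodic lift. Also, projection by $\pi$ preserves entropy.

\section{Injective codings}

We recall the Main Theorem of \cite{Buz}. Let $\pi$ be a Borel semiconjugacy from $\Sigma^\#$ to an automorphism of a standard Borel space, and assume that it is finite-to-one and has the Bowen property. Then there are a TMS $\wt\Sigma$ and a $1$--Lipschitz map $\Phi:\wt\Sigma\to\Sigma^\#$ s.t. $\pi\circ\Phi$ is an injective semiconjugacy, and $(\pi\circ\Phi)[\wt\Sigma^\#]$ carries all invariant probability measures of $\pi[\Sigma^\#]$.

\begin{corollary}\label{c-inj}
In the setting of Theorem \ref{t-main}, there are a TMS $\wt\Sigma$ and an injective map $\wt\pi:\wt\Sigma\to\NUH^\#$ that satisfy {\rm(1)}, {\rm(4)} and {\rm(5)}, s.t. $\wt\pi[\wt\Sigma^\#]$ has full measure for the lift of every adapted $\chi$--hyperbolic measure.
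\end{corollary}

\begin{proof}
By Theorem \ref{t-main}(3), Buzzi's theorem applies. Take $\wt\pi=\pi\circ\Phi$. Property (4) persists because $\Phi$ is $1$--Lipschitz. An invariant measure on $\wt\Sigma$ projects to a measure carried by $\NUH^\#$. The latter lifts to $\Sigma$, so (5) persists as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-smooth}]
Apply Theorem \ref{t-main} with $\Sing=\emptyset$, $\chi=0$ and $\Omega(n)=\sqrt n$. Every invariant measure is adapted, so part (1) follows from Theorem \ref{t-main}(2), (3) and (5). If $\varphi$ is $\alpha$--H\"older, the $n$--th variation of $\varphi\circ\vt\circ\pi$ is $O(e^{-\alpha\sqrt n})$, which is summable. The last assertion follows from Corollary \ref{c-inj}.
\end{proof}

\section{Equilibrium measures}

\begin{proof}[Proof of Theorem \ref{t-equil}]
Let $\varphi$ be H\"older continuous. An ergodic hyperbolic measure is $\frac1k$--hyperbolic for some integer $k\geq1$, so it suffices to count the $\chi$--hyperbolic ones for a fixed $\chi>0$. Apply Theorem \ref{t-main} with $\Sing=\emptyset$. The potential $\varphi\circ\vt\circ\pi$ is bounded and H\"older continuous. Since projection preserves entropy, its pressure is at most that of $\varphi$, which is finite.

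An ergodic $\chi$--hyperbolic equilibrium measure of $\varphi$ lifts to an ergodic measure on one of the countably many irreducible components of $\Sigma$. The lift is an equilibrium measure of $\varphi\circ\vt\circ\pi$ on that component. On an irreducible TMS, a bounded H\"older continuous potential of finite pressure has at most one equilibrium measure \cite[Theorem 1.1]{BS}; see \cite{Sar11} for the reduction from two-sided to one-sided shifts. The theorem follows.
\end{proof}

\end{document}
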